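\documentclass[reqno,12pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\numberwithin{equation}{section}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\SO}{SO}
\newcommand{\WFh}{\operatorname{WF}_h}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\smallsection}[1]{\medskip\noindent\textbf{#1.}}

\title[An almost sure fractal Weyl law]{An almost sure fractal Weyl law\\
for potentials on hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a fractal Weyl law, with equal upper and lower exponents, for
Schr\"odinger operators on every non-elementary convex co-compact hyperbolic
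manifold. For large $k$ and almost every $C^k$ potential supported outside
the convex core, the number of resonances in $[0,R]+i[-\beta,0]$ is
$R^{1+\delta+o(1)}$ whenever $(1-c)k\leq\beta<k-1$. Here $\delta$ is the
dimension of the limit set and $c>0$ depends only on the manifold. The metric
is not perturbed, and the potential may be arbitrarily small and have
arbitrarily small support. For the zero potential, where the conjecture
remains open, we show that the lower bound follows from a polynomial
resolvent estimate away from resonances.
\end{abstract}

\maketitle

\addtocounter{section}{1}

Let $(M,g)=\Gamma\backslash\mathbb H^n$ be a convex co-compact hyperbolic
manifold of infinite volume. We assume that $\Gamma$ is non-elementary, so
that its limit set $\Lambda_\Gamma$ has dimension $\delta\in(0,n-1)$. For a
real, bounded, compactly supported potential $V$, the resolvent
$$
\mathcal R_V(\lambda)=\Big(-\Delta_g-\frac{(n-1)^2}{4}+V-\lambda^2\Big)^{-1}:
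L^2_{\mathrm{comp}}(M)\to L^2_{\mathrm{loc}}(M)
$$
continues meromorphically from $\{\Im\lambda\gg1\}$ to $\mathbb C$. We count
its poles, the resonances, with multiplicities:
$$
\mathcal N_V([R_1,R_2],\beta)=\#\{\lambda\text{ resonance}:\
R_1\leq\Re\lambda\leq R_2,\ \Im\lambda\geq-\beta\}.
$$
The fractal Weyl conjecture~\cite{LSZ}, \cite[Conjecture~5]{ZwSurvey} predicts
that $\mathcal N_0([0,R],\beta)$ grows like $R^{1+\delta}$ when $\beta$ is
large. The upper bound is known, but the published lower bounds are at most
linear in $R$. We establish the conjectured exponent, from above and from
below, on every such manifold once a small random potential is added.

To define the potential, fix an integer $k$, an open coordinate cube $U$ of
side at most~1 whose closure lies in an embedded geodesic ball $B\subset M$,
and a nonzero function $\psi\geq0$ in $C_0^\infty((-\frac12,\frac12)^n)$. Let
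$\mathcal Q$ be the set of dyadic cubes $I$ with $3I\subset U$, and denote by
$x_I,\ell_I$ the center and the side of $I$. Given a real $V_0\in C_0^k(M)$, put
\begin{equation}
\label{e:potential}
V=V_0+\sum_{I\in\mathcal Q}\alpha_IW_I,\qquad
W_I(x)=\ell_I^{k+1}\psi\Big(\frac{x-x_I}{\ell_I}\Big),
\end{equation}
where the $\alpha_I$ are independent and uniformly distributed in $[-1,1]$.
The series converges in $C^k$, and scaling $\psi$ makes its sum as small as
we wish.

\begin{theo}
\label{t:weyl}
There exist $c,k_0>0$, depending only on $\Gamma$ and with $ck_0>1$, such that
the following holds. Let $k\geq k_0$, and assume that $\overline U$ and
$\supp V_0$ do not meet the convex core of $M$. Then almost surely, for all
$$
(1-c)k\leq\beta<k-1,\qquad\varepsilon>0,
$$
and all sufficiently large $R$,
\begin{equation}
\label{e:local-law}
R^{\delta-\varepsilon}\ \leq\ \mathcal N_V([R,R+3\log R],\beta)\ \leq\
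R^{\delta+\varepsilon}.
\end{equation}
In particular, $\mathcal N_V([0,R],\beta)=R^{1+\delta+o(1)}$ as $R\to\infty$.
\end{theo}

Since $V_0$ is arbitrary, \eqref{e:local-law} holds for a prevalent
set~\cite{HSY} of $C^k$ potentials supported in any given compact set which
has nonempty interior and misses the convex core. The upper bound holds for
every potential in this space. The lower bound holds for all
$\beta\geq(1-c)k$, wherever $U$ and $\supp V_0$ are located.

Theorem~\ref{t:weyl} does not settle the conjecture for $V=0$. It also does
not cover $C^\infty$ potentials, since the depth of the strip grows with $k$,
and we do not claim that the resonances found here are close to those of the
unperturbed operator. The theorem compares with earlier work as follows.

\noindent 1. Fractal upper bounds go back to Sj\"ostrand~\cite{SjFWL}. For
hyperbolic manifolds they are due to Zworski~\cite{ZwInv},
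Guillop\'e--Lin--Zworski~\cite{GLZ}, and Datchev--Dyatlov~\cite{DD}.
Dyatlov~\cite{Dy} bounded $\mathcal N_0([R,R+1],\beta)$ by
$CR^{m+\varepsilon}$ with $m=\min(2\delta+2\beta+1-n,\delta)$; see
Naud~\cite{Naud}, Soares~\cite{So1,So2}, and Cunningham~\cite{Cu} for other
improvements in narrow strips. The computations of Borthwick, Dyatlov, and
Weich in the appendix to~\cite{Dy} suggest that the exponent $\delta$ is
attained in wider strips. Our upper bound is deduced from the approximate
inverse of~\cite{Dy}.

\noindent 2. Lower bounds in strips were obtained from trace formulas by
Guillop\'e--Zworski~\cite{GZ}, Perry~\cite{Perry},
Jakobson--Naud~\cite{JN}, and Schenck~\cite{Schenck}. None of them is
superlinear. Nonnenmacher--Zworski~\cite{NZ} proved a fractal Weyl law for an
exactly solvable model, the Walsh quantized open baker's map.

\noindent 3. Generic perturbations are known to give the maximal number of
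resonances in large discs, see Christiansen--Hislop~\cite{CH},
Borthwick--Christiansen--Hislop--Perry~\cite{BCHP}, and
Borthwick--Crompton~\cite{BC}. The exponent there is $n$, regardless of the
trapped set.

\noindent 4. Weyl laws for small random perturbations of non-self-adjoint
operators were developed by Hager and Sj\"ostrand~\cite{HS,SjMult}, and
extended to resonances by Sj\"ostrand~\cite{SjRes}. Their leading terms are
ordinary phase space volumes. We borrow from~\cite{SjMult} the idea that the
symmetry of the kernel is what makes multiplicative perturbations sufficient.

\smallsection{Outline of the proof of Theorem~\ref{t:weyl}}
Following the heuristic of Schomerus and Tworzyd\l o~\cite{ST}, we compare
the number of resonances near $R$ with the effective rank of the cutoff wave
propagator at frequency $R$ and at a time $t$ of order $\log R$. Suppose that
the cutoff resolvent is $\mathcal O(R^K)$ away from resonances. Deforming a
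contour, in the spirit of~\cite{TZ,St}, writes the propagator as an operator
whose rank is at most the number of resonances, plus an error of size about
$R^Ke^{-\beta t}$. Three estimates then have to fit together.

First, for the potential~\eqref{e:potential} one can take
$K=k+\mathcal O(n)$, at any depth (\S\ref{s:random}). The reason is that the
second derivative, with respect to $V$, of the logarithm of the perturbation
determinant is essentially the square of the resolvent kernel. A logarithmic
derivative can be large only near a zero, so no lower bound on the determinant
is needed.

Second, a $C^k$ potential outside the convex core returns only a fraction
$\mathcal O(R^{-k})$ of an outgoing wave. As a result the upper bound
of~\cite{Dy} survives for $\beta<k-1$ (\S\ref{s:upper}).

At time $t=\log R$, the contour argument requires $\beta>k+\mathcal O(n)$,
which misses the range of the upper bound. The third estimate
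(\S\ref{s:singular}) closes this gap: the propagator still has
$R^{\delta-\varepsilon}$ polynomially large singular values at time
$t=(1+\sigma)\log R$, where $\sigma>0$ does not depend on $\varepsilon$. At
such times the rank depends on phases. We find inside the propagator a direct
sum of Fourier matrices between pieces of the limit set, and use exponential
mixing of the frame flow~\cite{SW} to show that most of them have nearly the
expected rank.

\smallsection{Resolvent bounds}
The lower bound in Theorem~\ref{t:weyl} is the combination of the next two
results. The first one does not use the dynamics of the geodesic flow. Denote
by $\mathbf d_V(\lambda)$ the minimum of 1 and the distance from $\lambda$ to
the set of resonances.

\begin{theo}
\label{t:resolvent}
Let $V$ be given by~\eqref{e:potential} with $k\geq9n+3$, and let
$\chi\in C_0^\infty(U)$. Then almost surely, for each $\beta>0$ there exists
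$C_0$ such that
$$
\|\chi\mathcal R_V(\lambda)\chi\|_{L^2\to L^2}\leq
|\lambda|^{k+15n+12}\,\mathbf d_V(\lambda)^{-8},\qquad
\Re\lambda\geq C_0,\quad|\Im\lambda|\leq\beta.
$$
\end{theo}

The second one is deterministic and includes the case $V=0$.

\begin{theo}
\label{t:criterion}
There exists $\sigma>0$ depending only on $\Gamma$ with the following
property. Let $V$ be real, bounded, and compactly supported, let
$\chi\in C_0^\infty(M)$ be nonzero, and let $K\geq0$ and
$\beta>(K+2)/(1+\sigma)$. Assume that
\begin{equation}
\label{e:hypothesis}
\|\chi\mathcal R_V(\lambda)\chi\|_{L^2\to L^2}\leq|\lambda|^K\quad\text{when }
\Re\lambda\gg1,\ \ -\beta\leq\Im\lambda\leq1,\ \
\mathbf d_V(\lambda)\geq|\lambda|^{-n}.
\end{equation}
Then $\mathcal N_V([R,R+3\log R],\beta)\geq R^{\delta-\varepsilon}$ for each
$\varepsilon>0$ and all large $R$.
\end{theo}

\section{Approximate inverses and the upper bound}
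\label{s:upper}

After collecting standard facts, we prove in this section the upper bound in
Theorem~\ref{t:weyl}, see Proposition~\ref{l:upper}.

\subsection{Geometry}
\label{s:geometry}

Fix $o\in\mathbb H^n$. For $\gamma\in\Gamma$ put $d_\gamma=d(o,\gamma o)$, and
let $\xi(\gamma)\in\mathbb S^{n-1}$ be the direction of $\gamma o$ seen
from~$o$. The Patterson--Sullivan measure of a ball of radius $\rho\leq1$
centered on $\Lambda_\Gamma$ is comparable to $\rho^\delta$. Together with
the shadow lemma~\cite{Su}, this gives
\begin{equation}
\label{e:count-upper}
\#\{\gamma:\ |d_\gamma-T|\leq C,\ |\xi(\gamma)-\xi|\leq\rho\}
=\mathcal O\big((\rho e^T)^\delta\big),\qquad\rho\geq e^{-T},
\end{equation}
uniformly in $\xi$. If $\mathcal U_\pm\subset\overline{\mathbb H^n}$ are open
sets meeting $\Lambda_\Gamma$, then by Roblin's equidistribution
theorem~\cite[Th\'eor\`eme~4.1.1]{Ro}, for large $T$,
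\begin{equation}
\label{e:count-lower}
\#\{\gamma:\ T\leq d_\gamma\leq T+1,\ \gamma o\in\mathcal U_+,\
\gamma^{-1}o\in\mathcal U_-\}\geq e^{\delta T}/C.
\end{equation}

Let $f:M\to[0,\infty)$ be the hyperbolic sine of the distance to the convex
core. It is convex along geodesics and $C^1$ outside the core. Where it is
positive, its lift to $\mathbb H^n$ is a supremum of hyperbolic sines of
signed distances to hyperplanes. Hence along unit speed geodesics, in the
sense of distributions,
\begin{equation}
\label{e:convexity}
\ddot f\geq f\quad\text{on }\{f>0\}.
\end{equation}

\subsection{Scattering resolvent}
\label{s:scattering}

The multiplicity of a resonance $\lambda_0\neq0$ is the rank of
$\oint_{\lambda_0}\mathcal R_V(\lambda)\,2\lambda\,d\lambda$. We use two
standard consequences, see~\cite[\S4.2 and \S C.4]{DZ}. The ranges of all
polar coefficients of $\mathcal R_V$ lie in the range of this integral, so for
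holomorphic $\varphi$ the residue of $\varphi\,\chi\mathcal R_V\chi$ has rank
at most the multiplicity. Also, if
$\mathcal R_V=B_1(1-\mathcal K)^{-1}B_2$, where $B_1,B_2,\mathcal K$ are
holomorphic and $\mathcal K$ is trace class, then the multiplicity is at most
the order of vanishing of $\det(1-\mathcal K)$.

We recall the framework of~\cite[\S2.2]{Dy}, which is based
on Vasy's work~\cite{Va}. Fix $0<\beta_0<k-1$ and a large compact subset of
$M$, and write
$$
\lambda=\omega/h,\qquad\omega\in\Omega=[1-2h,1+2h]+ih[-\beta_0,1].
$$
There are a closed manifold $M_{\mathrm{ext}}\supset M$ and a holomorphic
family of Fredholm operators
$$
\mathcal P=\mathcal P_h(\omega):\mathcal X\to\mathcal Y,\qquad
\mathcal X\subset H^k_h(M_{\mathrm{ext}}),\quad
\mathcal Y=H^{k-1}_h(M_{\mathrm{ext}}),
$$
which equals $h^2(-\Delta_g-\frac{(n-1)^2}4)-\omega^2$ near our compact set.
The resolvent $\mathcal R_0$ is obtained from $\mathcal P^{-1}$ by composition
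with holomorphic families. If $V\in C^k$ is supported in the compact set, then
$\mathcal R_V$ is obtained in the same way from $(\mathcal P+h^2V)^{-1}$. We
need two facts about~$\mathcal P$, both valid for small $h$.

(a) For each small $\varepsilon>0$ there are holomorphic families
$\mathcal Z,\mathcal A$ on $\Omega$ such that
\begin{equation}
\label{e:parametrix}
\mathcal Z\mathcal P=1-\mathcal A,\qquad
\|\mathcal Z\|_{\mathcal Y\to\mathcal X}\leq Ch^{-1-\beta_0-\varepsilon},\qquad
\|\mathcal A\|_{\HS(\mathcal X)}^2\leq Ch^{-\delta-\varepsilon},
\end{equation}
and $\|\mathcal A(\omega_0)\|\to0$ as $h\to0$, where $\omega_0=1+ih/3$. This
is~\cite[Propositions~2.1 and~3.1]{Dy} with $\rho=1-\varepsilon_0$,
$\rho'=\varepsilon_0$, and $\varepsilon_0$ small.

(b) Let $Q$ be a compactly microlocalized semiclassical pseudodifferential
operator on $M$, supported in our compact set, with nonnegative principal
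symbol, and elliptic on the trapped set in $\{|\xi|_g=1\}$. Then
$\mathcal G=(\mathcal P-iQ)^{-1}:\mathcal Y\to\mathcal X$ exists and has norm
$\mathcal O(h^{-1})$. Moreover it is outgoing: if $v$ is $h$-tempered,
compactly microlocalized, and supported in our compact set, then over this set
$\WFh(\mathcal Gv)$ lies in the union of $\WFh(v)$ and the forward geodesic
flowout of $\WFh(v)\cap\{|\xi|_g=1\}$. See~\cite[Theorems~4.8 and~4.9]{Va}
and the proof of~\cite[Lemma~2.2]{Dy}.

\subsection{The upper bound}

\begin{prop}
\label{l:upper}
Assume that $V\in C_0^k(M)$ is supported outside the convex core and that
$0\leq\beta<k-1$. Then
$\mathcal N_V([R,R+1],\beta)=\mathcal O(R^{\delta+\varepsilon})$ for each
$\varepsilon>0$.
\end{prop}

Fix $\beta_0\in(\beta,k-1)$ and put $h=1/R$. Choose $a>0$ such that $f>2a$ on
a compact neighborhood $Z$ of $\supp V$. The trapped set lies over the convex
core, so we can take $Q$ as in~(b) with $\WFh(Q)\subset\{f<a\}$. Since
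$\|\mathcal Gh^2V\|=\mathcal O(h)$, we may define
$$
\mathcal G_V=(\mathcal P+h^2V-iQ)^{-1}
=\sum_{j\geq0}(-\mathcal Gh^2V)^j\mathcal G.
$$

\begin{lemm}
\label{l:reflection}
We have $\|Q(\mathcal G_V-\mathcal G)Q\|_{\mathcal X\to\mathcal Y}\leq Ch^k$.
\end{lemm}

\begin{proof}
The terms of the series with $j>k$ contribute $\mathcal O(h^k)$. For any fixed
$\theta>0$, a partition of unity and smooth frequency cutoffs in coordinates
give $V=V^\sharp+V^\flat$, where $V^\sharp$ is smooth and supported in $Z$, and
$$
\WFh(V^\sharp)\subset\{|\xi|_g\leq\theta\},\qquad
\|(h\partial)^\alpha V^\flat\|_{L^\infty}\leq C_\theta h^k\quad
\text{for }|\alpha|\leq k.
$$
Thus $V^\flat$ has norm $\mathcal O(h^k)$ on $H^k_h$, and each term with
$1\leq j\leq k$ which contains $V^\flat$ is $\mathcal O(h^{j-1+k})$. It
remains to show that
$Q(\mathcal GV^\sharp)^j\mathcal GQ=\mathcal O(h^\infty)$ for $1\leq j\leq k$.

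For $b>0$ put
$\Sigma_b=\{(x,\xi):f(x)>a,\ \langle\xi,df(x)\rangle\geq b\}$. This set is
disjoint from $\WFh(Q)$. By convexity its intersection with $\{|\xi|_g=1\}$ is
forward invariant, so by~(b) the operator $\mathcal G$ preserves the property
of having wavefront set in $\Sigma_b$. Once a geodesic starting in $\{f<a\}$
has crossed $\{f=a\}$, it has $\dot f\geq0$, and $\dot f^2-f^2$ is
nondecreasing by~\eqref{e:convexity}. Hence $\dot f\geq a$ when it reaches
$Z$. So the range of $\mathcal GQ$ has wavefront set in $\Sigma_a$ over $Z$.
Each multiplication by $V^\sharp$ restricts the wavefront set to $Z$ and
changes $\Sigma_b$ to $\Sigma_{b-C\theta}$. We finish by taking
$\theta<a/(Ck)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{l:upper}]
Put $\mathcal T=1+\mathcal Gh^2V$ and
$\mathcal D=Q(\mathcal G_V-\mathcal G)$. We have
$\mathcal P+h^2V=(\mathcal P-iQ)\mathcal T+iQ$ and
$\mathcal T^{-1}=1-\mathcal G_Vh^2V$. Using
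$1=\mathcal G\mathcal P-i\mathcal GQ$ and
$\mathcal G_Vh^2V\mathcal G=\mathcal G-\mathcal G_V$, we obtain
$$
(\mathcal P+h^2V)\mathcal T^{-1}=\mathcal P-iQ\mathcal G_Vh^2V
=(1+i\mathcal D)\mathcal P+\mathcal DQ.
$$
The operators $\mathcal G_V-\mathcal G$ and $\mathcal D$ are bounded uniformly
in $h$. By Lemma~\ref{l:reflection}, both $\mathcal DQ$ and
$\mathcal D^2=\mathcal DQ(\mathcal G_V-\mathcal G)$ are $\mathcal O(h^k)$.
Hence $1+i\mathcal D$ has the bounded inverse
$(1-i\mathcal D)(1+\mathcal D^2)^{-1}$, and
$$
\mathcal P+h^2V=(1+i\mathcal D)(\mathcal P+\mathcal E)\mathcal T,\qquad
\|\mathcal E\|_{\mathcal X\to\mathcal Y}\leq Ch^k.
$$
Take $\varepsilon<k-1-\beta_0$ in~\eqref{e:parametrix}. Then
$\|\mathcal Z\mathcal E\|\to0$, and
$\mathcal A'=(1+\mathcal Z\mathcal E)^{-1}\mathcal A$ satisfies the same
bounds as $\mathcal A$. Moreover
$$
(\mathcal P+\mathcal E)^{-1}
=(1-\mathcal A'^2)^{-1}(1+\mathcal A')(1+\mathcal Z\mathcal E)^{-1}\mathcal Z.
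$$
So it suffices to count the zeros of $F=\det(1-\mathcal A'^2)$. As
in~\cite[\S4]{Dy}, the bound
$\|\mathcal A'^2\|_{\tr}\leq Ch^{-\delta-\varepsilon}$ gives
$\log|F|\leq Ch^{-\delta-\varepsilon}$ on $\Omega$. Together with
$\|\mathcal A'(\omega_0)\|\leq\frac12$, it also gives
$\log|F(\omega_0)|\geq-Ch^{-\delta-\varepsilon}$. By Jensen's inequality, $F$
has $\mathcal O(h^{-\delta-\varepsilon})$ zeros in
$[1,1+h]+ih[-\beta,\frac12]$.
\end{proof}

\section{Resolvent estimates for random potentials}
\label{s:random}

In this section $V$ is given by~\eqref{e:potential} with $k\geq9n+3$. We fix
$\beta$ and a point $\lambda$ with $|\Im\lambda|\leq\beta$ and
$R=\Re\lambda$ large. Constants do not depend on $\lambda$ or on the
coefficients $\alpha_I$. We prove the following estimate of Wegner type.

\begin{prop}
\label{l:wegner}
Let $\chi\in C_0^\infty(U)$. There exists $C$ such that for all
$\eta\in(0,1)$,
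$$
\mathbb P\big(\lambda\text{ is not a resonance and }
\|\chi\mathcal R_V(\lambda)\chi\|>C\eta^{-2}R^{k+15n+3}\big)\leq C\eta.
$$
\end{prop}

\subsection{Removing the diagonal singularity}

Identify $B$ with a ball in $\mathbb H^n$, and let $S_0$ be the resolvent of
$\mathbb H^n$ at $\lambda$, restricted to $L^2(B)$. The nontrapping
estimate~\cite{Va} gives $\|S_0\|\leq C/R$. So on $L^2(B)$ we can define
$$
S_V=(1+S_0V)^{-1}S_0,\qquad T_V=1_B\mathcal R_V(\lambda)1_B,\qquad
D_V=T_V-S_V,
$$
the last two when $\lambda$ is not a resonance. We have $\|S_V\|\leq C/R$,
and all three operators have symmetric kernels. The kernel $D_V(x,y)$ solves
$(-\Delta_g-\frac{(n-1)^2}4+V-\lambda^2)D_V=0$ in each variable in $B$. Since
$V$ is bounded in $C^k$, this kernel is continuous, and rescaled interior
elliptic estimates give
\begin{equation}
\label{e:interior}
r^j|\nabla_x^jD_V(x,y)|\leq C\sup_{|x'-x|\leq r}|D_V(x',y)|,\qquad j\leq k,
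\end{equation}
whenever $r\leq1/R$ and the ball on the right lies in $U$. Put
$\varrho(x)=\dist(x,\partial U)$, measured in our coordinates, and
$$
\Theta(V)=\sup_{x,y\in U}\varrho(x)^k\varrho(y)^k|D_V(x,y)|.
$$
This is finite unless $\lambda$ is a resonance, in which case we put
$\Theta(V)=\infty$.

Let $\mathcal Q_R=\{I\in\mathcal Q:\ell_I\leq1/R\}$, and write
$s_1\geq s_2\geq\dots$ for singular values. Piecewise Taylor approximation in
$x$ and~\eqref{e:interior} show that for $I,J\in\mathcal Q_R$,
\begin{equation}
\label{e:sing-local}
s_j(1_ID_V1_J)\leq Cj^{-k/n}\sup_{2I\times2J}|D_V|
\leq Cj^{-k/n}(\ell_I\ell_J)^{-k}\,\Theta(V).
\end{equation}

\subsection{The second logarithmic derivative}

For $W,W'\in C_0^\infty(U)$ consider the symmetric bilinear form
$$
\mathcal B_V(W,W')=\iint W(x)W'(y)D_V(x,y)^2\,dx\,dy
+\tr(WD_VW'S_V+WS_VW'D_V),
$$
where $dx,dy$ denote the Riemannian volume.

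\begin{lemm}
\label{l:log-derivative}
Let $I,J\in\mathcal Q_R$ and $\eta\in(0,1)$. Outside an event of probability
$C\eta$, either $\Theta(V)=\infty$ or
\begin{equation}
\label{e:B-bound}
|\mathcal B_V(W_I,W_J)|\leq
C\eta^{-2}(\ell_I\ell_J)^{-6n}(1+\Theta(V))^{3n/k}.
\end{equation}
\end{lemm}

\begin{proof}
By polarization it suffices to prove this bound for $\mathcal B_V(W,W)$, where
$W$ is $W_I$, $W_J$, or (if $I\neq J$) $W_I+W_J$. The probability space is
foliated by segments in the direction $W$. By Fubini's theorem it is enough to
show that on each segment the bound fails on a set of length at most $\eta$.
We may assume that $\Theta$ is finite somewhere on the segment. Choose a point
$V_1$ on it such that
\begin{equation}
\label{e:near-min}
1+\Theta(V_1)\leq2(1+\Theta(V))\quad\text{for all $V$ on the segment}.
\end{equation}
The segment is contained in $\{V_1+tW:|t|\leq2\}$.

Abbreviate $S=S_{V_1}$, $T=T_{V_1}$, $D=D_{V_1}$. For complex $|t|\leq8$ put
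$$
F(t)=\det\big((1+tWS)^{-1}(1+tWT)\big)=\det\big(1+t(1+tWS)^{-1}WD\big).
$$
This is a holomorphic function with $F(0)=1$. The operator $(1+tWS)^{-1}W$ is
uniformly bounded, and does not change when multiplied by $1_{I\cup J}$ on
either side. So $D$ can be replaced by $1_{I\cup J}D1_{I\cup J}$ in the
determinant. We have $\sum_j\log(1+Aj^{-k/n})\leq CA^{n/k}$ for $A\geq1$.
Hence Weyl's inequality and~\eqref{e:sing-local} give
$$
\log|F(t)|\leq\nu:=C(\ell_I\ell_J)^{-2n}(1+\Theta(V_1))^{n/k}.
$$
By Jensen's formula and the Borel--Carath\'eodory inequality, $F$ has
$\mathcal O(\nu)$ zeros $t_j$ in $\{|t|\leq4\}$, and
$F'/F=\sum_j(t-t_j)^{-1}+\mathcal O(\nu)$ in $\{|t|\leq3\}$. Outside a subset
of $[-2,2]$ of length $\eta$ we have $|t-t_j|\geq\eta/(C\nu)$ for all $j$, and
therefore
\begin{equation}
\label{e:cartan}
|(F'/F)'(t)|\leq C\eta^{-2}\nu^3.
\end{equation}

Now let $V=V_1+tW$ and $\Theta(V)<\infty$. Then $T_V=T(1+tWT)^{-1}$ and
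$S_V=S(1+tWS)^{-1}$, so $F'/F=\tr W(T_V-S_V)$. Differentiating again and using
the symmetry of $D_V(x,y)$, we get
$$
-(F'/F)'(t)=\tr(WT_VWT_V-WS_VWS_V)=\mathcal B_V(W,W).
$$
The lemma follows from~\eqref{e:cartan} and~\eqref{e:near-min}.
\end{proof}

\subsection{End of the proof}

Apply Lemma~\ref{l:log-derivative} to each pair $I,J\in\mathcal Q_R$, with
$\eta(\ell_I\ell_J)^{n+1}$ in place of $\eta$. The series
$\sum_I\ell_I^{n+1}$ converges. So outside an event of probability $C\eta$,
either $\Theta=\Theta(V)$ is infinite or
\begin{equation}
\label{e:B-all}
|\mathcal B_V(W_I,W_J)|\leq
C\eta^{-2}(\ell_I\ell_J)^{-8n-2}(1+\Theta)^{3n/k}\quad
\text{for all }I,J\in\mathcal Q_R.
\end{equation}
Assume that~\eqref{e:B-all} holds and that $1\leq\Theta<\infty$. Choose
$x,y\in U$ such that
$$
\Theta\leq2\varrho(x)^k\varrho(y)^kb,\qquad b:=|D_V(x,y)|,
$$
and put $r_x=\min(\varrho(x),1/R)$, $r_y=\min(\varrho(y),1/R)$. By the
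definition of $\Theta$, we have $|D_V|\leq2\cdot4^kb$ on the product of the
balls of radii $r_x/2$, $r_y/2$ around $x,y$. Take dyadic cubes $I\ni x$,
$J\ni y$ with sides comparable to $\theta r_x$, $\theta r_y$. If the constant
$\theta$ is small enough, then $I,J\in\mathcal Q_R$ and,
by~\eqref{e:interior}, $|D_V-D_V(x,y)|\leq b/10$ on $I\times J$. Since
$\psi\geq0$, there is no cancellation in the integral of $W_IW_JD_V^2$. We
estimate the trace terms by the first inequality in~\eqref{e:sing-local}, and
obtain
$$
|\mathcal B_V(W_I,W_J)|\geq
(\ell_I\ell_J)^{k+1}\big((\ell_I\ell_J)^nb^2/C-Cb\big).
$$
Comparing with~\eqref{e:B-all}, we find
$$
b^2\leq C\eta^{-2}(\ell_I\ell_J)^{-(k+9n+3)}\Theta^{3n/k}.
$$
We have $\ell_I\geq\varrho(x)/(CR)$, $\ell_J\geq\varrho(y)/(CR)$, and
$2k\geq k+9n+3$. Therefore
$$
\Theta^{2-3n/k}\leq C\eta^{-2}R^{2(k+9n+3)}.
$$
Since $(k+9n+3)/(1-\frac{3n}{2k})\leq k+15n+3$, this gives
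$\Theta\leq C\eta^{-2}R^{k+15n+3}$. Proposition~\ref{l:wegner} follows because
$\|\chi\mathcal R_V(\lambda)\chi\|\leq C(1+\Theta)$.\qed

\section{Singular value estimates}
\label{s:singular}

This section concerns the unperturbed operator. Recall that the resolvent of
$\mathbb H^n$ has kernel
\begin{equation}
\label{e:green}
\kappa(\lambda)e^{-sd}\,{}_2F_1\Big(s,\frac{n-1}2;s-\frac{n-3}2;e^{-2d}\Big),
\qquad s=\frac{n-1}2-i\lambda,
\end{equation}
where $d$ is the distance and
$\kappa(\lambda)=\frac12\pi^{-\frac{n-1}2}\Gamma(s)/\Gamma(s-\frac{n-3}2)$.
For bounded $\Im\lambda$ and large $\Re\lambda$ we have
$|\kappa(\lambda)|\asymp|\lambda|^{\frac{n-3}2}$. In the same region, the
hypergeometric factor is $1+\mathcal O(e^{-2d})$, with all derivatives in $d$,
as long as $d$ is bounded away from~0.

Let $\chi\geq0$ be a nonzero smooth function supported in a small embedded
ball, which we identify with a ball centered at $o\in\mathbb H^n$. Given small
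constants $\sigma,\varepsilon>0$, put
\begin{equation}
\label{e:propagator}
\begin{gathered}
N=\log R,\qquad t=(1+\sigma+\varepsilon)N,\qquad
\varphi(\lambda)=\frac{e^{-(\lambda-R)^2-it(\lambda-R)}}{\kappa(\lambda)},\\
\mathcal I_V=\int_{R-N+i/N}^{R+N+i/N}\varphi(\lambda)\,
\chi\mathcal R_V(\lambda)\chi\,d\lambda.
\end{gathered}
\end{equation}
Up to normalization, $\mathcal I_V$ is the cutoff wave propagator at time $t$
and frequency $R$.

\begin{prop}
\label{l:rank}
There exists $\sigma>0$ depending only on $\Gamma$ such that for all small
$\varepsilon>0$ and all large $R$, the operator $\mathcal I_0$ has at least
$R^{\delta(1-14\varepsilon)}$ singular values larger than $R^{-n/2}$.
\end{prop}

We begin with the kernel of $\mathcal I_0$.

\begin{lemm}
\label{l:kernel}
Up to an operator of norm $\mathcal O(R^{-\infty})$, the kernel of
$\mathcal I_0$ is
\begin{equation}
\label{e:kernel}
\chi(z)\chi(z')\sum_{|d_\gamma-t|\leq\varepsilon N}
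e^{iRd}e^{-\frac{n-1}2d}\,\mathfrak a(d),\qquad d=d(z,\gamma z').
\end{equation}
Here $\mathfrak a(d)=\sqrt\pi\,e^{-(d-t)^2/4}+o(1)$, and each derivative of
$\mathfrak a$ is bounded uniformly in $R$.
\end{lemm}

\begin{proof}
In the contour shifts below, the vertical sides contribute
$e^{-N^2}R^{\mathcal O(1)}$, which is negligible. Move the contour to
$\{\Im\lambda=n\}$, where the kernel of $\mathcal R_0$ is the convergent sum
of~\eqref{e:green} over $d=d(z,\gamma z')$, $\gamma\in\Gamma$. Let $H$ be a
large constant. Move the terms with $d_\gamma>t+\varepsilon N$ to
$\{\Im\lambda=H\}$, and those with $d_\gamma<t-\varepsilon N$ to
$\{\Im\lambda=-H\}$. Each of these terms with $\gamma\neq1$ is then
$\mathcal O(e^{-H|d_\gamma-t|})$. The term $\gamma=1$ is
$R^{\mathcal O(1)}e^{-Ht}$ by the nontrapping estimate.
By~\eqref{e:count-upper}, and since $H$ is arbitrary, the total is
$\mathcal O(R^{-\infty})$. Moving the remaining terms to the real axis
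gives~\eqref{e:kernel}.
\end{proof}

\subsection{Products of three group elements}

We use the upper half-space model, chosen so that
$0,\infty\in\Lambda_\Gamma$. The smallest sphere containing $\Lambda_\Gamma$
is then $\mathbb R^p\cup\{\infty\}$ for a subspace
$\mathbb R^p\subset\mathbb R^{n-1}$, $p\geq1$. It bounds a $\Gamma$-invariant
copy of $\mathbb H^{p+1}$. Let $\Gamma_+$ be the subgroup, of index at most 2,
which preserves the orientation of $\mathbb H^{p+1}$. By restriction it is a
torsion-free convex co-compact subgroup of $G=\SO(p+1,1)^\circ$, and it is
Zariski dense by the minimality of~$p$. For $v\in\mathbb R^p$ define the
isometries
$$
\iota(z)=z/|z|^2,\qquad n_v(z)=z+v,\qquad\bar n_v=\iota n_{-v}\iota,\qquad
a_\ell(z)=e^{-\ell}z.
$$

Assume that $\varepsilon\ll\sigma\leq\frac1{2n}$, and put
$$
L=(1-\sigma+\varepsilon)N,\qquad u=Re^{-L}=R^{\sigma-\varepsilon},
$$
so that $t=L+2\sigma N$. We will use the elements $\gamma=xmy$ whose factors
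lie in
$$
\begin{aligned}
X&=\{x\in\Gamma:\ 0\leq d_x-\sigma N\leq1,\ |\iota(x^{-1}o)|<\tfrac1{10}\},\\
\mathcal M_0&=\{m\in\Gamma_+:\ 0\leq d_m-L\leq1,\ |mo|<\tfrac1{10},\
|\iota(m^{-1}o)|<\tfrac1{10}\},\\
Y&=\{y\in\Gamma:\ 0\leq d_y-\sigma N\leq1,\ |yo|<\tfrac1{10}\}.
\end{aligned}
$$
By~\eqref{e:count-upper} and~\eqref{e:count-lower}, we have
$|X|\asymp|Y|\asymp e^{\delta\sigma N}$ and $|\mathcal M_0|\asymp e^{\delta L}$.

For $m\in\mathcal M_0$ put $v=m(0)\in\Lambda_\Gamma$ and
$w=\iota(m^{-1}(\infty))\in\iota\Lambda_\Gamma$. These points are
$\mathcal O(e^{-L})$ close to $mo$ and $\iota(m^{-1}o)$, so
$|v|,|w|<\frac18$. The map $n_{-v}m\bar n_{-w}$ fixes $0$ and $\infty$. Thus
$$
m=n_va_\ell O\,\bar n_w,\qquad\ell=L+\mathcal O(1),
$$
where $O$ is orthogonal and restricts to an element of $\SO(p)$, also denoted
by $O$. We call $(v,w,\ell,O)$ the coordinates of $m$.

Write the points $P=\bar n_v\iota(x^{-1}o)$ and $P'=\bar n_w(yo)$ as $(q,b)$
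and $(q',b')$, where the heights $b,b'$ are comparable to $e^{-\sigma N}$.
Then $d_{xmy}=d(\iota P,a_\ell OP')$, and the distance formula gives
$$
2\cosh d_{xmy}=\frac{e^\ell}{bb'}
\big(1-2e^{-\ell}\langle q,Oq'\rangle+e^{-2\ell}|P|^2|P'|^2\big).
$$
In particular $d_{xmy}=t+\mathcal O(1)=d_x+d_m+d_y+\mathcal O(1)$. Hence
\begin{equation}
\label{e:aligned}
xo\text{ and }xmo\text{ lie within }\mathcal O(1)\text{ of the segment }
[o,xmyo].
\end{equation}
Let $q_x(v)$ and $q_y(w)$ be the projections of $q$ and $q'$ to $\mathbb R^p$.
The orbit $\Gamma o$ stays at a fixed distance from $\mathbb H^{p+1}$, so the
other components of $q,q'$ are $\mathcal O(e^{-\sigma N})$. Both $Re^{-2L}$
and $Re^{-L-2\sigma N}$ tend to zero. We conclude that for some real numbers
$\theta_{xm},\theta'_{my}$,
\begin{equation}
\label{e:phase}
\begin{gathered}
e^{iRd_{xmy}}=e^{i\theta_{xm}}e^{i\theta'_{my}}\,\Phi_m(x,y)\,(1+o(1)),\\
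\Phi_m(x,y):=\exp\big(-2iRe^{-\ell}\langle q_x(v),Oq_y(w)\rangle\big).
\end{gathered}
\end{equation}
The maps $\bar n_w$, $|w|\leq\frac14$, are uniformly bi-Lipschitz on
$\{|z|\leq\frac12\}$. So~\eqref{e:count-upper} gives
\begin{equation}
\label{e:frostman}
\#\{y\in Y:\ |q_y(w)-q_0|\leq r\}\leq Cr^\delta|Y|,\qquad
q_0\in\mathbb R^p,\quad r\geq e^{-\sigma N},
\end{equation}
and the same bound holds for the points $q_x(v)$, $x\in X$.

\subsection{A fourth moment bound}

We show that the $X\times Y$ matrix $\Phi_m$ has small Schatten norm
$\|\Phi_m\|_4$ for most $m$. We first check that the coordinates of $m$ do not
concentrate. Put $p_*=1+\dim\SO(p)$.

\begin{lemm}
\label{l:equidistribution}
There exists $c_0\in(0,1]$ depending only on $\Gamma$ such that for small
$\rho\geq e^{-c_0L}$, at most $Ce^{\delta L}\rho^{2\delta+p_*}$ elements of
$\mathcal M_0$ have coordinates within $\rho$ of a given point
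$(v_1,w_1,\ell_1,O_1)$.
\end{lemm}

\begin{proof}
Let $\mu$ be the Bowen--Margulis--Sullivan probability measure on
$\Gamma_+\backslash G$. On compact subsets of $G$, its lift is comparable to
the product of the Patterson--Sullivan measures in the endpoints
$g(0),g(\infty)$ and Haar measure on the fiber $\{a_\ell\}\times\SO(p)$.
Sarkar and Winter~\cite[Theorem~1.1]{SW} proved that for some $\eta_0>0$ and
$r\in\mathbb N$, all compactly supported $f_1,f_2$, and all $\ell>0$,
\begin{equation}
\label{e:mixing}
\Big|\int f_1(g)f_2(ga_\ell)\,d\mu(g)-\mu(f_1)\mu(f_2)\Big|\leq
Ce^{-\eta_0\ell}\|f_1\|_{C^r}\|f_2\|_{C^r}.
\end{equation}
Let $B_1,B_2\subset G$ be the balls of radius $C_1\rho$, in a left invariant
metric, around $n_{v_1}O_1$ and $\bar n_{-w_1}$. For each $m$ being counted,
put
$$
E_m=\big\{n_vO\,n_{e^{-\ell}z}\,\bar n_{z'}\,a_sO':\
|z|,\,|z'|,\,|s|,\,\dist(O',1)\leq\rho\big\}.
$$
Right multiplication by $a_\ell$ takes the element displayed to
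$m\,\bar n_{-w}\,n_z\,\bar n_{e^{-\ell}z'}\,a_sO'$. So for a large constant
$C_1$ we have $E_m\subset B_1$ and $E_ma_{\ell_1}\subset mB_2$. For small
$\rho$, the translates of each ball by $\Gamma_+$ are disjoint. Hence the sets
$E_m$ are disjoint, and $B_1$ injects into $\Gamma_+\backslash G$.

The endpoint $g(0)$ of $g\in E_m$ ranges over the ball of radius
$\rho e^{-\ell}$ around $v\in\Lambda_\Gamma$. For each value of it, the
endpoint $g(\infty)$ covers the neighborhood $\{|z|\geq2/\rho\}$ of
$\infty\in\Lambda_\Gamma$. Therefore
$\mu(E_m)\geq e^{-\delta L}\rho^{2\delta+p_*}/C$. On the other hand, balls of
radius $2C_1\rho$ with the centers above have measure
$\mathcal O(\rho^{2\delta+p_*})$. Applying~\eqref{e:mixing} to bump functions
equal to 1 on $B_1$ and $B_2$, we get
$$
\sum_m\mu(E_m)\leq C\rho^{2(2\delta+p_*)}+Ce^{-\eta_0L}\rho^{-2r}.
$$
If $c_0$ is small, the first term dominates and the lemma follows.
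\end{proof}

From now on we fix $\sigma=c_0/(2n)$.

\begin{lemm}
\label{l:fourth}
At least half of the elements $m\in\mathcal M_0$ satisfy
\begin{equation}
\label{e:fourth}
\|\Phi_m\|_4^4\leq CNu^{-\delta}|X|^2|Y|^2.
\end{equation}
\end{lemm}

\begin{proof}
The formula in~\eqref{e:phase} defines a matrix $\Phi$ for all
$|v|,|w|\leq\frac14$, $|\ell-L|\leq C$, and $O\in\SO(p)$. Put
$$
\Psi(v,w,\ell,O)=\frac{\|\Phi\|_4^4}{|X|^2|Y|^2}
=\frac1{|X|^2|Y|^2}\sum_{x,x'\in X}\Big|\sum_{y\in Y}
e^{i\langle\zeta_{xx'},q_y\rangle}\Big|^2,
$$
where $\zeta_{xx'}=2Re^{-\ell}O^{-1}(q_x-q_{x'})$. Fix $v,w,x,x'$ and let
$(\ell,O)$ be uniformly distributed. If $q_x\neq q_{x'}$, the law of
$\zeta_{xx'}$ is at most a constant times the normalized Lebesgue measure on
the ball of radius $r_1=Cu|q_x-q_{x'}|$ around $0$ in $\mathbb R^p$. Majorize
the indicator of this ball by a nonnegative function whose Fourier transform
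is supported in the ball of radius $1/r_1$. The mean of the squared inner sum
is then at most
$$
C\,\#\{(y,y'):|q_y-q_{y'}|\leq1/r_1\}\leq C|Y|^2(1+u|q_x-q_{x'}|)^{-\delta},
$$
by~\eqref{e:frostman}. The last bound is trivial when $q_x=q_{x'}$. Summing
dyadically in $|q_x-q_{x'}|$ and using~\eqref{e:frostman} for $X$, we obtain
\begin{equation}
\label{e:average}
\iint\Psi(v,w,\ell,O)\,d\ell\,dO\leq CNu^{-\delta}\quad\text{for all }v,w.
\end{equation}

Take $\rho=u^{-n}$. By the choice of $\sigma$ we have $\rho\geq e^{-c_0L}$.
The function $\Psi$ has Lipschitz constant $\mathcal O(u)$, so it varies by
$\mathcal O(u^{-\delta})$ on balls of radius $\rho$. The coordinate $v$ lies in
$\Lambda_\Gamma$ and $w$ lies in $\iota\Lambda_\Gamma$, so the range of each is
covered by $\mathcal O(\rho^{-\delta})$ such balls. Cover the range of
$(\ell,O)$ by boundedly overlapping balls of radius $\rho$, each of measure
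comparable to $\rho^{p_*}$. Lemma~\ref{l:equidistribution}
and~\eqref{e:average} now give
$$
\sum_{m\in\mathcal M_0}\Psi(m)\leq Ce^{\delta L}Nu^{-\delta},
$$
and Markov's inequality finishes the proof.
\end{proof}

We next thin out $\mathcal M_0$ so that different blocks cannot interact.

\begin{lemm}
\label{l:selection}
There exists $\mathcal M\subset\mathcal M_0$ with
$|\mathcal M|\geq e^{\delta L}R^{-13\delta\varepsilon}$, such that each
$m\in\mathcal M$ satisfies~\eqref{e:fourth} and, for $m,m'\in\mathcal M$ and
$g,g'\in\Gamma$,
\begin{equation}
\label{e:no-conflict}
mg=g'm',\quad d_g,d_{g'}\leq6\varepsilon N\quad\Longrightarrow\quad
m=m',\quad g=g'=1.
\end{equation}
\end{lemm}

\begin{proof}
There are $\mathcal O(R^{12\delta\varepsilon})$ pairs $(g,g')$. For a pair
other than $(1,1)$, the solutions $m$ of $mg=g'm$, if any, form a coset of the
centralizer of $g\neq1$. This centralizer is infinite cyclic, and translation
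lengths in $\Gamma$ are bounded below. So $\mathcal O(N)$ solutions lie in
$\mathcal M_0$. Remove all these solutions, and all elements
violating~\eqref{e:fourth}. For small $\varepsilon$, at least $e^{\delta L}/C$
elements remain. Join two of them, $m\neq m'$, by an edge if $mg=g'm'$ for
some pair. This graph has degree $\mathcal O(R^{12\delta\varepsilon})$, and we
let $\mathcal M$ be a maximal independent set.
\end{proof}

\subsection{End of the proof}

Let $b(z,\xi)$ be the Busemann function of $\xi\in\mathbb S^{n-1}$, normalized
by $b(o,\xi)=0$ and decreasing towards $\xi$. For $z,z'$ near $o$ we have, with
all derivatives,
\begin{equation}
\label{e:busemann}
d(z,\gamma z')=d_\gamma+b(z,\xi(\gamma))+b(z',\xi(\gamma^{-1}))
+\mathcal O(e^{-d_\gamma}).
\end{equation}
The remainder is $o(1/R)$ for all $\gamma$ in~\eqref{e:kernel}. Take
$\chi_1\in C_0^\infty$ supported in the same ball and equal to 1 on
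$\supp\chi$, and put $e_\xi=\chi_1e^{-iRb(\cdot,\xi)}$. Consider the matrix
with rows indexed by $X\times\mathcal M$ and columns indexed by
$\mathcal M\times Y$,
$$
\mathbf A_{(x,m),(m',y)}=\int e_{\xi(xm)}\cdot
\mathcal I_0\,e_{\xi((m'y)^{-1})}\,dz.
$$

\noindent\emph{Comparison with $\mathcal I_0$.} Integration by parts gives
$|\langle e_\xi,e_{\xi'}\rangle|\leq C_j(1+R|\xi-\xi'|)^{-j}$ for all $j$.
By~\eqref{e:aligned}, we have $d_{xm}=(1+\varepsilon)N+\mathcal O(1)$, and the
map $(x,m)\mapsto xm$ has bounded multiplicity. So by~\eqref{e:count-upper},
each ball of radius $R^{-1+\varepsilon}$ contains $\xi(xm)$ for
$\mathcal O(R^{2\delta\varepsilon})$ pairs $(x,m)$. By Schur's test, the Gram
matrix of the functions $e_{\xi(xm)}$ has norm
$\mathcal O(R^{2\delta\varepsilon})$. The same holds for the columns, and
therefore
\begin{equation}
\label{e:compare}
s_j(\mathbf A)\leq CR^{2\delta\varepsilon}s_j(\mathcal I_0).
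\end{equation}

\noindent\emph{Block structure.} Insert~\eqref{e:kernel} into an entry of
$\mathbf A$. By~\eqref{e:busemann} and integration by parts, the term of
$\gamma$ is $\mathcal O(R^{-\infty})$ unless
\begin{equation}
\label{e:directions}
|\xi(\gamma)-\xi(xm)|\leq R^{-1+\varepsilon},\qquad
|\xi(\gamma^{-1})-\xi((m'y)^{-1})|\leq R^{-1+\varepsilon}.
\end{equation}
Two rays from $o$ at an angle at most $R^{-1+\varepsilon}$ stay within
$\mathcal O(1)$ of each other up to time $(1-\varepsilon)N$. So the first
condition puts $xmo$ within $4\varepsilon N+\mathcal O(1)$ of the point of
$[o,\gamma o]$ at time $(1+\varepsilon)N$. The distance from this point to
$\gamma o$ differs from $\sigma N$ by at most $\varepsilon N$. The second
condition and~\eqref{e:aligned} put $\gamma y^{-1}o$ within $\mathcal O(1)$ of
the point of $[o,\gamma o]$ at distance $\sigma N$ from $\gamma o$. Hence
$d(xmo,\gamma y^{-1}o)\leq6\varepsilon N$, that is, $\gamma=xmgy$ with
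$d_g\leq6\varepsilon N$. Symmetrically, $\gamma=xg'm'y$ with
$d_{g'}\leq6\varepsilon N$. By~\eqref{e:no-conflict}, $m=m'$ and
$\gamma=xmy$.

For $\gamma=xmy$, the two differences in~\eqref{e:directions} are
$\mathcal O(R^{-1-\varepsilon})$ by~\eqref{e:aligned}, and
$d_\gamma=t+\mathcal O(1)$. So the integrand does not oscillate, and the entry
equals $e^{-\frac{n-1}2t}e^{iRd_\gamma}(c_\gamma+o(1))$ with
$1/C\leq c_\gamma\leq C$. We now use~\eqref{e:phase}. After multiplying its
rows and columns by numbers of modulus one, $\mathbf A$ becomes
$$
e^{-\frac{n-1}2t}\bigoplus_{m\in\mathcal M}\mathbf B_m+\mathcal O(R^{-\infty}),
\qquad|\mathbf B_m(x,y)|\leq C,\quad
\Re\big(\overline{\Phi_m(x,y)}\,\mathbf B_m(x,y)\big)\geq\frac1C.
$$

\noindent\emph{Rank of a block.} Put $j=\lfloor u^\delta/N^2\rfloor$. Split the
singular value decomposition of $\mathbf B_m$ into its first $j$ terms and the
rest. H\"older's inequality for Schatten norms gives
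$$
|X||Y|/C\leq\Re\tr(\Phi_m^*\mathbf B_m)\leq
j^{1/4}\|\mathbf B_m\|_2\|\Phi_m\|_4+s_{j+1}(\mathbf B_m)\|\Phi_m\|_1.
$$
By~\eqref{e:fourth}, the first term on the right is
$\mathcal O(N^{-1/4}|X||Y|)$. Since $\|\Phi_m\|_1\leq|X||Y|$, we get
$s_{j+1}(\mathbf B_m)\geq1/C$.

We have $e^{\delta L}u^\delta=R^\delta$, so
$(j+1)|\mathcal M|\geq R^{\delta(1-14\varepsilon)}$. By~\eqref{e:compare},
$\mathcal I_0$ has at least this many singular values larger than
$R^{-2\delta\varepsilon}e^{-\frac{n-1}2t}/C$. Since $\sigma\leq\frac1{2n}$,
this quantity exceeds $R^{-n/2}$ for small $\varepsilon$.
Proposition~\ref{l:rank} is proved.\qed

\section{Proof of Theorems~\ref{t:weyl}--\ref{t:criterion}}
\label{s:proofs}

\begin{proof}[Proof of Theorem~\ref{t:resolvent}]
It suffices to treat each integer $\beta$ separately. Put $K_0=k+15n+3$, and
for a large integer $R$ let
$\Omega_R=[R-2,R+2]+i[-\beta-1,\beta+1]$. For every $V$ the resonances have
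zero area. So Proposition~\ref{l:wegner} and Fubini's theorem give
$$
\mathbb E\int_{\Omega_R}\|\chi\mathcal R_V(\lambda)\chi\|^{1/4}\,
d\Re\lambda\,d\Im\lambda\leq CR^{K_0/4}.
$$
By Markov's inequality and the Borel--Cantelli lemma, almost surely the
integral is at most $R^{K_0/4+2}$ for all large integers $R$. The integrand is
subharmonic away from resonances. Let $R$ be the integer nearest to
$\Re\lambda$, and average over the disc of radius $\mathbf d_V(\lambda)$ around
$\lambda$. This gives
$\|\chi\mathcal R_V(\lambda)\chi\|\leq R^{K_0+8}\mathbf d_V(\lambda)^{-8}$,
which implies the theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:criterion}]
Let $\sigma$ be given by Proposition~\ref{l:rank}. At the cost of a constant
in~\eqref{e:hypothesis}, we may assume that $\chi$ is as
in~\S\ref{s:singular}. We use the notation~\eqref{e:propagator}, and put
$$
\mathcal N=\mathcal N_V([R-N,R+N],\beta).
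$$
It suffices to prove that $\mathcal N\geq R^{\delta(1-14\varepsilon)}$ for all
small $\varepsilon$ and large $R$. We may assume that
$\mathcal N\leq R^\delta$.

On the contour in~\eqref{e:propagator}, self-adjointness bounds both
$\mathcal R_V$ and $\mathcal R_0$ on $L^2$ by $N/R$, and
$|e^{-it(\lambda-R)}|\leq C$. The resolvent identity then gives
\begin{equation}
\label{e:duhamel}
\|\mathcal I_V-\mathcal I_0\|\leq CR^{\frac{3-n}2}(N/R)^2=o(R^{-n/2}).
\end{equation}

Fix a nondegenerate compact interval inside $((K+2)/(1+\sigma),\beta)$. Since
$\mathcal NR^{-n}\to0$, we can choose $\beta'$ in this interval and
$N'\in[N-1,N-\frac12]$ so that the bottom and the vertical sides of the
rectangle
$$
[R-N',R+N']+i[-\beta',1/N]
$$
are at distance at least $2R^{-n}$ from all resonances.
Then~\eqref{e:hypothesis} applies on these three sides. Use the residue
theorem for $\varphi\,\chi\mathcal R_V\chi$ in this rectangle. Because of the
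Gaussian factor, the top side gives $\mathcal I_V+\mathcal O(R^{-\infty})$, and
the vertical sides give $\mathcal O(R^{-\infty})$. The bottom side contributes
$$
\mathcal O\big(R^{\frac{3-n}2+K}e^{-\beta't}\big)
=\mathcal O\big(R^{-\frac{n+1}2}\big).
$$
By~\S\ref{s:scattering}, the sum of the residues has rank at most
$\mathcal N$. Together with~\eqref{e:duhamel}, this shows that
$s_{\mathcal N+1}(\mathcal I_0)=o(R^{-n/2})$. Proposition~\ref{l:rank} now
gives $\mathcal N\geq R^{\delta(1-14\varepsilon)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:weyl}]
Fix $0<c<\sigma/(1+\sigma)$. Take $k_0\geq9n+3$ so large that $ck_0>1$ and
$$
(1-c)(1+\sigma)k>k+23n+14\quad\text{for all }k\geq k_0.
$$
Fix a nonzero $\chi\in C_0^\infty(U)$. By Theorem~\ref{t:resolvent}, almost
surely~\eqref{e:hypothesis} holds for all $\beta$, with $K=k+23n+12$. For
$\beta\geq(1-c)k$, Theorem~\ref{t:criterion} then gives the lower bound
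in~\eqref{e:local-law}. For $\beta<k-1$, Proposition~\ref{l:upper} gives the
upper bound. Summing~\eqref{e:local-law} over consecutive intervals, we obtain
$\mathcal N_V([0,R],\beta)=R^{1+\delta+o(1)}$.
\end{proof}

\end{document}
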